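# Coherent sheaves on generic hyperkähler manifolds: purity, formality and deformation invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the abelian and derived categories of coherent sheaves on a compact hyperkähler manifold do not depend on the generic complex structure, and that the derived category is formal. We also prove that Ext groups of hyperholomorphic reflexive sheaves with arbitrary singularities have constant dimension along the whole twistor line, which settles two conjectures of Markman and Mehrotra. Both results follow from a purity theorem and a decomposition theorem for coherent intersection complexes on twistor space.

## 1. Introduction

Let $M$ be a compact connected hyperkähler manifold of real dimension $4n$, with twistor space $\pi:Z\to\mathbb P^1$ and fibres $X_\zeta$. A point $\zeta$ is *generic* if all rational $(p,p)$-classes on $X_\zeta$ are $SU(2)$-invariant. All but countably many points are generic.

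### Previous results

Verbitsky proved that $\mathrm{Coh}(X)$ is independent of the generic complex structure for K3 surfaces and tori [V5, V6]. There, all proper subvarieties are finite and all reflexive sheaves are locally free. On other hyperkähler manifolds both properties can fail. For those, one knew how to match subvarieties and stable reflexive sheaves [V3], but not the extensions between them.

For hyperholomorphic *vector bundles*, cohomology has constant dimension along the twistor line [V1], and derived endomorphisms are formal; see [MO] and, for K3 surfaces, [KL]. As noted in [MMV, §1.1], constancy was known only in the locally free case. Markman and Mehrotra conjectured that vanishing of $H^1$ persists along twistor lines for two classes of reflexive sheaves [MM, Conjectures 1.7 and 1.12]. The second class consists of sheaves with a single singular point. In [MMV], rigidity was proved for one important sheaf on squares of manifolds of $K3^{[n]}$-type of non-maximal Picard rank. A structure theorem for *isolated* singularities of hyperholomorphic sheaves is [V3, Theorem 6.1].

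### New results

**Theorem A.** *For generic $\zeta,\zeta'$ there is a $\mathbb C$-linear exact equivalence $D^b_{\rm coh}(X_\zeta)\simeq D^b_{\rm coh}(X_{\zeta'})$ which restricts to an equivalence*
$$\mathrm{Coh}(X_\zeta)\simeq \mathrm{Coh}(X_{\zeta'}).$$
*It preserves $\mathcal O$, each skyscraper $\mathbb C_x$, supports, ranks and local freeness. Moreover, $D^b_{\rm coh}(X_\zeta)$ is formal: it has a set of generators whose dg category is quasi-equivalent to its cohomology.*

Mumford–Tate generic complex structures in one deformation class are joined by chains of twistor lines with generic intersection points [V5, Theorem 4.5]. This gives:

**Corollary.** *Any two very general irreducible holomorphic symplectic manifolds of the same deformation type have equivalent abelian and derived categories of coherent sheaves.*

The next theorem holds at every point of the twistor line, including the projective fibres.

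**Theorem B.** *Let $E,F$ be polystable hyperholomorphic reflexive sheaves on $M$, with twistor deformations $E_\zeta,F_\zeta$. For every $k$, the dimension of $\mathrm{Ext}^k(E_\zeta,F_\zeta)$ is independent of $\zeta\in\mathbb P^1$. So is the quasi-isomorphism class of the dg algebra $R\mathrm{Hom}(E_\zeta,E_\zeta)$.*

The case $E=\mathcal O$, $k=1$ gives both conjectures of [MM].

Theorems A and B rest on a Hodge theory for singular coherent complexes. Write $K(k)=K\otimes\pi^*\mathcal O(k)$ and $K\langle k\rangle=K[-k](k)$, and let $K_\zeta$ be the derived restriction of $K$ to $X_\zeta$. Let $Y\subset M$ be an irreducible trianalytic subvariety and $E$ an instanton (§2) on its normalization. In §7 we construct the middle-perversity extension $IC(Y,E)\in D^b_{\rm coh}(Z)$. We call finite direct sums of complexes $IC(Y,E)\langle k\rangle$ *pure*.

**Theorem C.**

1. *(Purity.) If $K$ is pure, then $R^k\pi_*K$ is a direct sum of copies of $\mathcal O(k)$.*
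2. *(Hard Lefschetz.) For $K=IC(Y,E)$, the $k$-th power of the conjugate holomorphic symplectic form induces an isomorphism $H^{n-k}(K_\zeta)\cong H^{n+k}(K_\zeta)$.*
3. *(Decomposition.) Derived duals and derived tensor products of pure complexes are pure.*
4. *(Generation.) For generic $\zeta$, the complexes $IC(Y,E)_\zeta$ generate $D^b_{\rm coh}(X_\zeta)$ as a triangulated category.*

### Method and sources

Sections 3 and 4 show that every singularity of an instanton is conical, and that it is resolved, together with its metric, by a canonical sequence of blow-ups. Section 6 proves purity by $L^2$ Hodge theory for complete HKT metrics. Section 7 proves the decomposition theorem, and §8 derives the equivalences.

The use of twistor lines through a point to produce a contraction is Verbitsky's [V2, V3], as are the Kähler identities for HKT metrics [V4]. Weights are understood as in Simpson [Si]. Coherent intersection complexes come from [AB], and Schnell [Sch] conjectured that there should be a theory of "hyperkähler perverse sheaves". The vanishing argument in Proposition 6.1 is in the spirit of [DF, Gr]. Section 7 follows the pattern of [dCM]. The idea that positivity over the twistor line forces formality is from [KL]. We implement it with the Berthelot–Ogus décalage, as presented in [BMS, §6].

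## 2. Conventions and quoted results

In §§2–4 the manifold $M$ need not be compact. Write the complexified tangent bundle as $T\otimes H$. Here $H=\mathbb C^2$, and both factors have a parallel quaternionic structure $j$. For $\zeta=[h]\in\mathbb P(H)$ we have $T^{0,1}X_\zeta=T\otimes h$. So the relative tangent bundle of $Z=\mathrm{Tw}\,M$ is $T(1)$, and the relative $(0,q)$-forms are $\Lambda^qT^*(q)$.

Let $\ell_x=\{x\}\times\mathbb P^1$, and let $\tau$ be the real structure of $Z$. Codimensions of trianalytic sets are **quaternionic** unless stated otherwise. Restrictions and fibres of complexes are derived.

We use the following results.

**(F1)** [V2; V5, §2] A trianalytic set is locally a finite union of totally geodesic hyperkähler submanifolds. Its normalization $\nu:\hat Y\to M$ is therefore a hyperkähler immersion. If $M$ is compact and $\zeta$ is generic, every subvariety of $X_\zeta$ is trianalytic.

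**(F2)** [KV] Pullback $E\mapsto\mathrm{Tw}\,E$ is an equivalence between bundles with a connection of $SU(2)$-invariant curvature and holomorphic bundles on $Z$ that are trivial on all $\ell_x$.

**(F3)** [BS] Consider a Hermitian holomorphic bundle with locally $L^2$ curvature, defined outside a closed set of locally finite Hausdorff measure in real codimension four. It extends to a reflexive sheaf. If the metric is Hermitian–Einstein, local sections of this sheaf are bounded, and the metric is smooth wherever the sheaf is locally free. Such metrics are called *admissible*. Every stable reflexive sheaf on a compact Kähler manifold has one.

**(F4)** [Ti; CS, §2; SW] For an admissible Hermitian–Einstein metric, the Chern–Weil forms of $\mathrm{ch}_1$ and $\mathrm{ch}_2$ are closed currents representing these classes. At each point, some sequence of rescalings converges smoothly, up to gauge, outside a closed cone of locally finite measure in real codimension four. The limit is admissible, and its curvature is killed by the radial vector field.

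An *instanton* is a Hermitian bundle with a unitary connection, defined outside a closed set as in (F3), whose curvature is $SU(2)$-invariant and locally $L^2$. By (F3) it defines reflexive sheaves $E_\zeta$ on $X_\zeta$ and $\mathcal E$ on $Z$. The connection extends precisely over the locally free locus of $E_\zeta$. So its singular set $S$ is independent of $\zeta$, hence trianalytic. For compact $M$, the sheaves $E_\zeta$ are the polystable hyperholomorphic reflexive sheaves of [V3].

## 3. Singularities are conical

### 3.1. Tameness

**Lemma 3.1.** *Let $S$ be a nowhere dense trianalytic set, and $E$ a unitary bundle with invariant curvature on $M\setminus S$. Suppose that $\mathrm{Tw}\,E$ extends to a coherent sheaf $\mathcal E$ on $Z$. Then for local sections $s,s'$ of $\mathcal E$, the function $\langle s,s'\rangle$ on $X_\zeta$ is locally a quotient of real analytic functions.*

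*Proof.* We may take $\mathcal E$ reflexive. By Hartogs' theorem, the metric extends to a holomorphic pairing $\mathcal E\otimes\overline{\tau^*\mathcal E}\to\mathcal O_Z$.

The space $\mathcal M$ of sections of $\pi$ near $\ell_x$ is a complexification of $M$. Let $\mathrm{ev}:\mathcal M\times\mathbb P^1\to Z$ be the evaluation map. The direct image of $\mathrm{ev}^*\mathcal E$ on $\mathcal M$ is coherent. Near any $y\in M\setminus S$ it is locally free, has fibre $E_y$, and generates $\mathrm{ev}^*\mathcal E$.

Choose sections $e_i$ of this direct image near $x$ which generically form a basis. The functions $\langle e_i,e_k\rangle$ are restrictions of holomorphic functions on $\mathcal M$. Along $\mathcal M\times\{\zeta\}$, the sections $s,s'$ are meromorphic combinations of the $e_i$. ∎

**Lemma 3.2.** *If in addition $M$ is compact, then $E$ is an instanton.*

*Proof.* Parallel summands inherit the hypothesis, so assume the connection is irreducible. Let $F$ be the reflexive hull of $\mathcal E|_{X_\zeta}$. By Lemma 3.1 and the Łojasiewicz inequality, local sections of $(\Lambda^pF)^{**}$ and of its dual have norm $O(\mathrm{dist}(\cdot,S)^{-N})$ for some $N$.

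Let $s$ be a nonzero map from a Hermitian–Einstein line bundle $L$ to one of these sheaves. Off $S$ we have $\Delta\log|s|\ge C\deg L$ with $C>0$. The inequality extends across $S$, because $S$ has real codimension at least four and $\log|s|$ grows at most logarithmically. Hence $\deg L\le0$. If equality holds, $|s|$ is constant, and $s$ is parallel by the Bochner formula.

Apply this to the determinants of $F$, of $F^*$, and of saturated subsheaves of $F$. We find that $F$ is stable of degree zero.

Let $h_0$ be its admissible metric. The identity map from $(F,h_0)$ to $E$ has polynomial growth, since local sections of $F^*$ are $h_0$-bounded. The same argument shows that it is parallel. ∎

### 3.2. Standard charts

Fix $x\in M$, and let $V$ be its real tangent space. This is a flat hyperkähler manifold, and $\mathrm{Tw}\,V=T_x\otimes\mathcal O(1)$ is the normal bundle of $\ell_x$. Let $\delta_t$ denote dilation by $t$.

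For $a\in\mathbb P^1$, the sections of $\pi$ near $\ell_x$ that pass through $(x,a)$ identify the germs $(X_\zeta,x)$ for all $\zeta\ne a$. Go from $\zeta_0$ to $\zeta_1$ using $a$, and return using another point $a'$. The result is an automorphism $\gamma$ of $(X_{\zeta_0},x)$ whose derivative is a scalar $\lambda$, a cross-ratio of the four points. Choose the points so that $0<|\lambda|<1$.

By Poincaré's theorem, there is a unique coordinate, tangent to the identity, in which $\gamma$ is multiplication by $\lambda$. Transport this coordinate along the sections through $(x,a)$, both in $Z$ and in $\mathrm{Tw}\,V$. Over any disc relatively compact in $\mathbb P^1\setminus\{a\}$, we obtain an isomorphism of germs
$$\theta:(Z,\ell_x)\to(\mathrm{Tw}\,V,\ell_0).$$
We call $\theta$ a *standard chart*. The construction preserves every smooth trianalytic germ at $x$. So $\theta$ makes all such germs linear, and restricts to a standard chart on each.

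### 3.3. Comparison with the tangent cone

Call an instanton on $V$ *conical* if, off its singular set, it is pulled back by $p:V\setminus0\to\mathbb{HP}^{n-1}$. Its twistor sheaf is then obtained from a graded reflexive module $G$ on $T_x$ by twisting with $\mathcal O(1)$.

**Proposition 3.3.** *Let $E$ be an instanton near $x$. There are a conical instanton $E^x$ on $V$, an $\mathbb H^*$-invariant open cone $\Gamma\subset V$, and unitary frames of $E$ and $E^x$ on $\Gamma$ near the vertex (the second pulled back by $p$), with the following property. Each standard chart lifts to an isomorphism $\mathcal E\cong\theta^*\mathcal E^x$ whose matrix on $\Gamma$ tends to $1$ at the vertex.*

*Proof.* **Step 1: a rate of convergence.** Use normal coordinates, with $r=|v|$ and $R=r\partial_r$. In these coordinates $S$ is a union of quaternionic subspaces. Take a limit $E^x$ along $t_i\to0$ as in (F4), with exceptional cone $\Sigma\supset S$.

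The limit is a dilation-invariant instanton, so its singular set is a union of quaternionic subspaces. Its curvature is $SU(2)$-invariant and killed by $R$, hence also by $IR,JR,KR$. Since $\mathbb H^*$ is simply connected, $E^x$ is conical.

The link of $\Sigma$ has Hausdorff dimension at most $4n-5$. Its image in $\mathbb{HP}^{n-1}$ therefore misses a closed ball. Let $\Gamma$ be the cone over this ball. We will shrink the ball finitely many times without comment.

Let $\Theta$ be the curvature of $E$. By Lemma 3.1, the suprema over $\Gamma\cap\{r=t\}$ of
$$r^{k+2}|\nabla^k\Theta|\qquad\text{and}\qquad r^{k+1}|\nabla^k(\iota_R\Theta)|$$
are subanalytic functions of $t$. Each is thus zero or asymptotic to a multiple of a power of $t$. Along $t_i$, the first is bounded and the second tends to zero. Hence the first is bounded for all small $t$, and the second decays like a positive power of $t$.

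Integrating in radial gauge, we see that the rescaled connections converge on $\Gamma$, in every $C^k$, at a polynomial rate. The limit must be $E^x$. So in a suitable unitary frame, the connection matrix of $E$ is
$$\omega=p^*\bar\omega+\omega_1,\qquad |\omega_1|+r|\partial\omega_1|=O(r^{\epsilon-1}),\qquad 0<\epsilon\le\tfrac12, \tag{1}$$
where $p^*\bar\omega$ is the connection matrix of $E^x$.

**Step 2: transport along lines through the singular point.** For small $v\in\Gamma$, let $s_v:\mathbb P^1\to M$ be the projection of the section through $(x,a)$ and $(v,\zeta_0)$. Put $\rho=\mathrm{dist}(\zeta,a)$. Comparison with the flat model gives
$$s_v(\zeta)=q(\zeta)v+O(|v|^2\rho),\qquad q(\zeta)\in\mathbb H,\quad |q|\asymp\rho,$$
with a smooth error term. So $s_v$ stays in the cone, and dividing by $q$ shows that $|d(p\circ s_v)|=O(|v|/\rho)$.

The derivative of $s_v$ at $a$ is complex linear for the complex structure $a$. In a coordinate $z$ at $a$, this gives $s_v=zw+O(|v||z|^2)$ with $|w|\asymp|v|$. Dividing by $z$ shows that $|d(p\circ s_v)|=O(1)$. Together with (1), these two bounds give
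$$|s_v^*\omega|=O(|v|^\epsilon\rho^{\epsilon-1}).$$
In the same way, locally in $v\ne0$, the $v$-derivative of $s_v^*\omega$ is $O(\rho^{\epsilon-1})$, and $\omega(\partial_vs_v)$ is bounded.

Hence $v\mapsto s_v^*\omega$ is a $C^1$ map to $L^{b}(\mathbb P^1)$ for some $b>2$, of norm $O(|v|^\epsilon)$. By a Neumann series, the equation
$$\bar\partial g+(s_v^*\omega)^{0,1}g=0,\qquad g(\zeta_0)=1,$$
has a unique solution $g_v\in W^{1,b}\subset C^0$. It is $C^1$ in $v$, and $g_v=1+O(|v|^\epsilon)$.

This transport is also holomorphic in $v$. Indeed, let $e(v)$ be a holomorphic section of $E_{\zeta_0}$. By integrability, $\nabla_{\bar v}(g_ve)$ is holomorphic along $\mathbb P^1\setminus\{a\}$. It is bounded and vanishes at $\zeta_0$. After multiplying by $g_v^{-1}$, Liouville's theorem shows that it is zero.

**Step 3: iteration.** By Step 2, $\gamma$ lifts to $E_{\zeta_0}$ over the cone, with matrix $1+O(r^\epsilon)$. The matrices of its iterates therefore converge uniformly, to a matrix $1+O(r^\epsilon)$. By (1), in the linearizing coordinate, $(\gamma^m)^*\omega$ converges to $p^*\bar\omega$. So the limit matrix is a holomorphic isomorphism $E_{\zeta_0}\cong E^x_{\zeta_0}$ over the cone near its vertex. Extend it in $\zeta$ by Step 2. For $E^x$, the transport matrix is $1$.

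**Step 4: extension to a full neighbourhood.** The isomorphism and its inverse are sections of reflexive sheaves, which are locally kernels of maps between free sheaves. It therefore suffices to extend holomorphic functions $f$ from $\Gamma\cap\{r<r_0\}$ to a neighbourhood of $0$, with $\zeta$ as a parameter.

Expand $f=\sum_{k\in\mathbb Z}f_k$ into homogeneous components. The cone $\Gamma$ contains a punctured complex 2-plane. All derivatives of $f_k$ of order greater than $k$ have negative degree, so they vanish on this plane by Hartogs' theorem. Hence $f_k$ is a polynomial, and it is zero for $k<0$.

Cauchy's estimates give $|f_k|\le C^{k+1}$ on a fixed ball in $\Gamma$. As $f_k$ has degree $k$, the same bound holds on the unit ball with another $C$. So the series converges near $0$. ∎

Call a local isomorphism $(Z,\mathcal E)\cong(\mathrm{Tw}\,V,\mathcal E^x)$ over $\mathbb P^1$ *asymptotic* if it is the identity on $\ell_x$ and its normal bundle, and its matrix tends to $1$ as above. Since the frames are unitary, duals and $\tau$-conjugates of asymptotic isomorphisms are asymptotic.

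**Lemma 3.4.** *Two asymptotic isomorphisms differ by an automorphism $u$ such that $u_t=\delta_t^{-1}u\delta_t$ extends holomorphically to $t=0$, with $u_0=1$.*

*Proof.* For the underlying map this follows from $du=1$. The sheaf map extends over $\Gamma$, with limit $1$. So its negative Laurent coefficients in $t$ vanish on an open set, and hence everywhere. ∎

We use this as follows. Consider a vector bundle lying over $\ell_0$, constructed from $\mathcal E^x$ functorially and compatibly with holomorphic parameters. If dilations act on it by scalars, then the action of $u_t$ is independent of $t$, so $u$ acts trivially. The local identifications of such a bundle with its counterpart for $\mathcal E$ therefore glue over all of $\mathbb P^1$.

## 4. Resolution of an instanton

Let $d(x)$ be the dimension of the space $T_0$ of values at $x$ of holomorphic vector fields on $X_\zeta$ that lift to $E_\zeta$. These vector fields form a coherent sheaf. By Proposition 3.3, the germ $(X_\zeta,E_\zeta)$ is isomorphic to $(T_x,G)$ for every $\zeta$. So $d$ is independent of $\zeta$, and the sets $\{d\le k\}$ are trianalytic.

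Taking homogeneous components, we see that each constant vector field in $T_0$ lifts to an operator of degree $-1$ on $G$. This operator is locally nilpotent, so $G$ is a polynomial extension of its kernel. Iterating, $G$ is pulled back from a graded module on $T_x/T_0$.

The Euler field also lifts, so $d>d(x)$ off $T_0$. Thus $T_0$ is the germ of $\{d\le d(x)\}$ at $x$, and $S=\{d<2n\}$.

The *arrangement* of $E$ consists of the local branches of the sets $\{d\le k\}$, $k<2n$, and their intersections. It is linear in standard charts, and $G$ is pulled back from the quotient of $T_x$ by the smallest member. Write $c_Y$ for the codimension of a member $Y$.

Let $\beta:\tilde Z\to Z$ be obtained by blowing up the $\mathrm{Tw}\,Y$ in order of increasing dimension. By [DCP], it has the following properties.

- It is the closure of $Z\setminus\mathrm{Tw}\,S$ in the fibre product of the individual blow-ups.
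- It is smooth over $\mathbb P^1$, and the exceptional divisor $D=\sum D_Y$ has relative normal crossings.
- Near each point there are a chain $Y_1\subset\dots\subset Y_m$ and linear coordinates $(z^0,\dots,z^m)$ with $Y_i=\{z^i=\dots=z^m=0\}$, such that $\beta$ is given by
$$z^i=t_1\cdots t_i\,(1,u^i)\quad(i\ge1),\qquad D_{Y_i}=\{t_i=0\}. \tag{2}$$
The ideal of every member pulls back to a monomial in the $t_i$.

A general fibre of $D_Y\to\mathrm{Tw}\,Y$ is a projective space modified in complex codimension at least two. So it contains general lines, and $\mathcal O(D_Y)$ has degree $-1$ on them.

**Proposition 4.1.** *The bundle $\mathrm{Tw}\,E$ extends uniquely to a vector bundle $\tilde E$ on $\tilde Z$ which is trivial on these general lines. The metric of $E$ is locally comparable to a smooth metric on $\tilde E$.*

*Proof.* **Uniqueness.** The identity between two extensions is meromorphic along $D$, because their direct images have the same reflexive hull. A pole of order $k>0$ would give a nonzero section of a sum of copies of $\mathcal O(-k)$ on a general line. So neither the identity nor its inverse has poles. This argument is local on $Z$, is purely holomorphic, and allows parameters.

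**Existence.** We induct on the codimension of the smallest member $Y$ through $x$. By Proposition 3.3 we may replace $E$ by $E^x$.

Off $Y$, the extension exists by induction. By uniqueness it is equivariant under dilations and under translations along $Y$. It therefore descends to a bundle $\tilde G$ on the induced modification $\tilde{\mathbb P}$ of the projectivized normal space of $Y$. The blown-up space maps to $\tilde{\mathbb P}$, and we define $\tilde E^x$ as the pullback of $\tilde G$.

The sheaf on $\mathbb P(T_x)$ defined by $G$ is trivial on general fibres of $\mathbb P(T_x)\to\mathbb{HP}^{n-1}$, hence on general lines. So $\tilde G$ is trivial on general lines.

**The metric.** Lift the lines $\ell_y$, $y\notin S$, to $\tilde Z$. Suppose $y_i=\exp_x v_i\to x$. After passing to a subsequence, the component of $v_i$ normal to each member $Y'$ has a limiting direction. In the blow-up of $\mathrm{Tw}\,Y'$, the lifts of $\ell_{y_i}$ converge to the twistor line of that direction. So the lifts converge in $\tilde Z$ to a section, which we call a *limit line*.

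We claim that $\tilde E$ is trivial on all limit lines, by the same induction. The parts of $\tilde Z$ and of its flat model lying over $\ell_x$ and $\ell_0$ are canonically identified. By Lemma 3.4, so are the restrictions of $\tilde E$ and $\tilde E^x$ to them. Under this identification, $\ell_{y_i}$ and $\ell_{v_i}$ have the same limit.

The image of $\ell_{v_i}$ in $\tilde{\mathbb P}$ does not change if we replace $v_i$ by its normalized component normal to $Y$. These unit vectors converge to a point off $Y$, where the claim holds by induction. This proves the claim.

By uniqueness, the metric extends to a perfect pairing of $\tilde E$ with $\overline{\tau^*\tilde E}$. Over a compact subset of $M$, the lifted lines and their limits form a compact family. On this family, $H^0(\ell,\tilde E)$ is a continuous vector bundle with a continuous nondegenerate Hermitian form, and evaluation at every point of $\ell$ is an isomorphism. This gives the comparison of metrics. ∎

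## 5. Linear algebra

A *polarized space* is a finite-dimensional graded space $A$ with a nondegenerate Hermitian form $Q$, pairing $A^k$ with $A^{-k}$, and a self-adjoint operator $N$ of degree two, such that:

- (hard Lefschetz) $N^k:A^{-k}\to A^k$ is bijective for $k\ge0$;
- $\varepsilon_kQ(u,N^ku)>0$ for nonzero primitive $u\in A^{-k}$, where the $\varepsilon_k$ are fixed signs with $\varepsilon_{k+2}=-\varepsilon_k$.

Replacing $N$ by $-N$ only changes the signs. For primitive $u\in A^{-k}$, put
$$*\frac{N^au}{a!}=\varepsilon_k\frac{N^{k-a}u}{(k-a)!}.$$
Then $Q(\cdot,*\,\cdot)$ is a positive definite metric. The adjoint $\Lambda$ of $N$ satisfies $\Lambda N^au=a(k-a+1)N^{a-1}u$, and $[N,\Lambda]=\deg$. All commutators are graded.

**Lemma 5.1.** *Let $D_h$, $h\in H$, be anticommuting operators of degree one, linear in $h$ and commuting with $N$. Suppose that, with a fixed sign,*
$$Q(D_{jh}u,u')=\pm(-1)^{\deg u}Q(u,D_hu'). \tag{3}$$
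*Then $D_{jh}^*=\pm[D_h,\Lambda]$ with a fixed sign. Moreover $[D_h,D_h^*]=|h|^2\Delta$, where $\Delta$ is independent of $h$ and commutes with $N$ and $\Lambda$. The same holds for differential operators on a bundle of polarized spaces, when $Q$ is obtained by integration.*

*Proof.* By (3), $D_{jh}^*=\pm(-1)^{\deg}*D_h*$. For primitive $u\in A^{-k}$ we have $N^{k+1}D_hu=0$, so $D_hu=u_0+Nu_1$ with $u_0,u_1$ primitive. Both $[D_h,\Lambda]$ and $\varepsilon_k\varepsilon_{k-1}*D_h*$ send $N^au/a!$ to
$$\frac{N^{a-1}u_0}{(a-1)!}-(k-a+1)\frac{N^au_1}{a!}.$$
Since $\varepsilon_k\varepsilon_{k-1}=\pm(-1)^k$, the first assertion follows.

By the Jacobi identity, $[D_h,[D_{h'},\Lambda]]$ is antisymmetric in $h,h'$. It is thus $\det(h,h')$ times a fixed operator. Its commutator with $N$ is $[D_h,[D_{h'},\deg]]=0$. Finally, $\Delta$ is self-adjoint, so it also commutes with $\Lambda$. ∎

Let $T$ be a complex vector space with a quaternionic structure. A bivector is *positive* if it equals $\sum v_a\wedge jv_a$ for a basis $(v_a,jv_a)$. A *polarized $\Lambda^\bullet T$-module* is a graded module with a form $Q$ such that:

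- the operators $e_v$, $v\in T$, satisfy the analogue of (3);
- every positive bivector polarizes the module, with the same signs $\varepsilon_k$.

We use the following case of the Cattani–Kaplan theorem [CK, Theorem 3.3; CKS, §4]. Suppose that $N,N'$ commute and that $aN+bN'$ polarizes $A$ for all $a,b>0$. Let $W$ be the weight filtration of $N$, centred at $0$. Then
$$N'^k:\mathrm{Gr}^W_lA^{-l-k}\xrightarrow{\ \sim\ }\mathrm{Gr}^W_lA^{-l+k}\qquad(k\ge0). \tag{4}$$
Indeed, the even and odd parts of $A$, viewed as real vector spaces, are polarized mixed Hodge structures of Hodge–Tate type. They define nilpotent orbits, and (4) is the statement about their relative weight filtrations.

**Lemma 5.2.** *Let $A$ be a direct summand of a polarized $\Lambda^\bullet(T\oplus T')$-module. Let $N\in\Lambda^2T$ and $N'\in\Lambda^2T'$ be positive. Then $A\cong\bigoplus_kA_k[-k]$ as a $\Lambda^\bullet T$-module, where:*

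1. *for every $v\in T$, the cohomology $H(A_k,e_v)$ satisfies hard Lefschetz for $N$;*
2. *for $P_k=\bigoplus_{i\le k}A_i[-i]$ we have $N'P_k\subset P_{k+2}$ and $N'^k:\mathrm{Gr}^P_{-k}\cong\mathrm{Gr}^P_k$.*

*Proof.* Define $P_kA^d=W_{k-d}A^d$. We first show that the $P_k$ are $\Lambda^\bullet T$-submodules and that (1) and (2) hold for the graded pieces. These statements pass to summands, so we may assume $A$ polarized. Statement (2) is then (4).

Split $W$ compatibly with degrees, and let $s_t$ act by $t^{l/2}$ in weight $l$. Transport the polarization $(Q,tN+N')$ by $s_t$. As $t\to\infty$, it converges to $(\mathrm{gr}\,Q,\ \mathrm{gr}\,N+\mathrm{gr}\,N')$. The limit form is nondegenerate, and the limit operator satisfies hard Lefschetz by (4). So the limit is a polarization, and the transported metrics converge to its metric.

Write a positive bivector as $\sum e_{v_a}e_{jv_a}$. Lemma 5.1 and $[N,\Lambda]=\deg$ give, in the metric of this bivector,
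$$\sum_e(e^*e-ee^*)=\pm2\deg,$$
where $e$ runs over all $e_{v_a}$ and $e_{jv_a}$. Taking traces over degrees at most $d$ bounds the norms of the operators $e$ in terms of the dimensions of the $A^k$ alone.

Apply this to $tN+N'$. For $v\in T$, the operator $s_t\sqrt t\,e_vs_t^{-1}$ stays bounded as $t\to\infty$. Hence $e_vW_l\subset W_{l-1}$, which means that $e_v$ preserves $P$.

On $\mathrm{Gr}\,A$ we have two commuting $\mathfrak{sl}_2$-actions, and $\Lambda=\Lambda_N+\Lambda_{N'}$. The operators $e_v$ commute with $N'$ and preserve $k$, so they commute with $\Lambda_{N'}$. By Lemma 5.1, the Laplacian $[e_v,e_v^*]$ therefore preserves $k$. It commutes with $N+N'$, hence with $N$. Its kernel on $\mathrm{Gr}^P_k$ is thus an $N$-stable summand with an $N$-stable complement. This proves (1).

It remains to split $P$, which is Deligne's argument [De]. Suppose the graded pieces lie in $[-m,m]$, with $m>0$. The isomorphism $N'^m:P_{-m}\to A/P_{m-1}$ splits off both $P_{-m}$ and $N'^mP_{-m}$. Compress $N'$ to the remaining summand and induct on $m$. ∎

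## 6. Hodge theory

### 6.1. Complete metrics

Let $E$ be an instanton on a hyperkähler manifold of real dimension $4m$ with metric $g$, and let $U$ be its smooth locus. On $\Lambda^\bullet T^*\otimes E$, let $D_h$ be the alternated covariant derivative along $T\otimes h$. This is the $\bar\partial$ operator of the complex structure $[h]$. It is linear in $h$, so the $D_h$ anticommute. Write $D_0,D_1$ for the standard basis.

The structure $j$ and the metric of $E$ give an antilinear map $j$ from $E$-valued to $E^*$-valued forms, with $jD_h=D_{jh}j$. We integrate top-degree forms using the parallel trivialization of $\Lambda^{2m}T^*$, that is, against the holomorphic volume form. By Stokes' theorem,
$$Q(\alpha,\alpha')=\int\alpha\wedge j\alpha'$$
satisfies (3) on compactly supported forms. Degrees are shifted to be centred at zero whenever §5 is applied.

An $SU(2)$-invariant metric $g'$ is the same thing as a form $\Omega=\sum w_a\wedge jw_a\in\Lambda^2T^*$. The operator $N=\Omega\wedge$ is a pointwise polarization. The associated metric is the usual $g'$-norm, integrated against the density $\Omega^m/m!$, which is
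$$\mu=(\mathrm{vol}_g\,\mathrm{vol}_{g'})^{1/2}.$$

Suppose that $D_h\Omega=0$ for all $h$ (the HKT condition) and that $g'$ is complete. Lemma 5.1 and the usual cutoff argument then give:

**(H)** *The space $\mathcal H$ of $L^2$ harmonic forms is independent of $h$ and stable under $N$ and $\Lambda$. So it satisfies hard Lefschetz and the positivity condition of §5. Every $D_h$-closed $L^2$ form differs from its harmonic projection by an $L^2$ limit of forms $D_h\gamma$ with $\gamma$ compactly supported.*

In particular, a closed $L^2$ form that pairs nontrivially with a closed $E^*$-valued $L^2$ form has nonzero harmonic projection. We will not need $\mathcal H$ to be finite-dimensional.

For a real function $f$, put
$$q(f)(\xi)=\sum_{L\in\{1,I,J,K\}}\mathrm{Hess}f(L\xi,L\xi).$$
This tensor corresponds to a constant multiple of $D_0D_1f$, which is closed for all $D_h$. If $r_Y$ is the distance to a totally geodesic quaternionic submanifold $Y$, then
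$$q(\log r_Y)(\xi)=r_Y^{-2}\bigl(4|\xi^\perp|^2-2|\xi^{\rm rad}|^2\bigr)+O(|\xi|^2).$$
Here $\xi^\perp$ is the normal component and $\xi^{\rm rad}$ is the component in $\mathbb H\,\partial_r$. In flat space the error term vanishes.

Choose a function $\varphi$ which is locally $\sum_Y\log r_Y$ plus a smooth function, where the sum runs over the arrangement. Put
$$g'=Cg+q(\varphi).$$
On a compact manifold we take $C$ large. For a conical instanton we take $\varphi=\sum\log r_Y$ and $C=1$.

The metric $g'$ is comparable to $g+\sum_Y r_Y^{-2}|\xi^\perp|^2$. By (2), it is locally comparable to a smooth metric on the logarithmic tangent bundle of $(\tilde X_\zeta,D)$. Likewise, $g'+g_{\mathbb P^1}$ is comparable to a logarithmic metric on $\tilde Z$. In particular $g'$ is complete.

Since the Jacobian of (2) is $\prod t_i^{2c_{Y_i}-1}$, we get
$$\mu\asymp\prod_i|t_i|^{2c_{Y_i}-2}\cdot(\text{Lebesgue measure}).$$
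Set
$$B=\sum_Y(c_Y-1)D_Y,\qquad\text{so that}\qquad\omega_{\tilde Z/Z}=\mathcal O(2B+D).$$
By Proposition 4.1, **smooth forms with values in $\tilde E(B)$ are locally $L^2$**, locally uniformly in $\zeta$. Note also that the forms $D_h\varphi$ are $g'$-bounded.

### 6.2. Self-duality

Define $P(E)=R\beta_*\tilde E(B)$.

**Proposition 6.1.** *The map $P(E)\to R\beta_*\tilde E(B+D)$ is an isomorphism. Hence, by duality for $\beta$, the natural pairing $P(E)\otimes P(E^*)\to\mathcal O_Z$ is perfect.*

*Proof.* The statement is local. We induct on the codimension $c$ of the smallest member. By §§3–4 and (F2), we may assume that $E$ is conical on $V=\mathbb H^c$, with smallest member $0$. We may also fix $\zeta$.

Let $B',D'$ be the divisors on $\tilde{\mathbb P}$ defined by the other members. By induction, $\tilde G(B')$ and $\tilde G(B'+D')$ have the same derived direct image on $\mathbb P^{2c-1}$. The same holds for $\tilde G^*$. So only the divisor over $0$ matters, and we must show that
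$$H^*(\tilde{\mathbb P},\tilde G(B')(-c))=0.$$

Suppose that $\alpha$ is a closed $(0,k)$-form with nonzero class. By Serre duality and the induction hypothesis, it pairs nontrivially with a closed form $\alpha'$ with values in $\tilde G^*(B')(-c)$. Pull both forms back to $V\setminus S$, where they are homogeneous of degree $-c$.

Now use the metric $q(\varphi)$ alone. It is positive definite, dilation-invariant, and complete on $(V\setminus S)/2^{\mathbb Z}$. The holomorphic volume form has degree $2c$. So $D_h$, $N$ and $Q$ descend to this quotient on forms satisfying $\delta_2^*\alpha=2^{-c}\alpha$, and (H) holds there.

The form $\Omega$ is the differential of a bounded invariant form, so $N$ acts by zero on $\mathcal H$. By hard Lefschetz, $\mathcal H$ is concentrated in degree $c$.

On the other hand, let $\vartheta=\bar\partial\log|z|^2$. Integration along the fibres $\mathbb C^*/2^{\mathbb Z}$ gives $\int\vartheta\wedge\alpha\wedge\alpha'\neq0$. All these forms are $L^2$, and $\vartheta$ is bounded. So both $\alpha$ and $\vartheta\wedge\alpha$ have nonzero harmonic projection. Their degrees differ, which is a contradiction. ∎

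### 6.3. Global and local purity

For a graded $\Lambda^\bullet T_x$-module $A$, let
$$\mathrm{Lin}(A)=\Bigl(A\otimes\mathcal O,\ \sum z^ie_i\Bigr)$$
be the associated complex with linear differential. Conversely, the Atiyah class makes the cohomology of the fibre of any perfect complex a module over the exterior algebra of the tangent space. For a minimal free complex, the action is the derivative of the differential.

Call $K\in D^b_{\rm coh}(Z)$ *linear* if it satisfies the following two conditions.

**(L1)** For every $x$, we have $\mathcal H^k(K|_{\ell_x})=A_x^k\otimes\mathcal O(k)$ for vector spaces $A^k_x$, and $K\cong\mathrm{Lin}(A_x)$ in standard charts at $x$.

The jump loci of $\dim A_x$ are then trianalytic. Consider a locally closed trianalytic submanifold on which this dimension is constant. By (F2), the spaces $A^k_x$ form bundles with connection on it.

**(L2)** These bundles have parallel Hermitian metrics.

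From now on $M$ is compact. Let $Y\subset M$ be irreducible and trianalytic of codimension $c$, and let $E$ be an instanton on $\hat Y$. Put
$$K(Y,E)=\nu_*P(E)\langle c\rangle .$$

**Proposition 6.2.** *The complex $K=K(Y,E)$ satisfies statements 1 and 2 of Theorem C. It is linear, and each $A_x$ is a polarized $\Lambda^\bullet T_x$-module.*

*Proof.* We treat two cases together.

*Global case.* Work on $\hat Y$ as in §6.1, and let $\mathcal R^k=R^k\pi_*P(E)$.

*Local case.* Let $E$ be conical on a quaternionic subspace $i:V'\subset V$, and let $\mathcal R^k=\mathcal H^k((i_*P(E))|_{\ell_0})$. We compute this with the Koszul resolution of $\ell_0$ in $\mathrm{Tw}\,V$. That is, we tensor the forms on $V'\setminus S$ with $\Lambda^bT_x^*(-b)$, placed in degree $-b$, and add to $D_h$ the contraction with the position vector.

The new operators $D_h$ are again anticommuting derivations, linear in $h$, with $jD_h=D_{jh}j$. Define $Q$ using the top component in both exterior factors. Then (3) holds.

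For a positive bivector $\sigma=\sum v_a\wedge jv_a$, put
$$N=\Omega\wedge{}+\sum\iota_{jv_a}\iota_{v_a}.$$
This commutes with $D_h$. It is a pointwise polarization, because the operator $*$ on the Koszul factor preserves $Q$ and turns the second term into exterior multiplication by a positive form. So (H) holds. The Koszul complex is exact away from the origin, so classes are represented by compactly supported forms on the blow-up of $V'$.

**Purity.** In both cases, a cohomology class on the fibre over $\zeta$ is represented by a smooth form with values in $\tilde E(B)$, which is $L^2$. Harmonic projection gives a map from this cohomology to $\mathcal H$. The map is injective by (H), since the pairing with the corresponding cohomology for $E^*$ is perfect by Proposition 6.1 and duality.

These maps define a holomorphic map
$$\mathcal R^k\to\mathcal H^k\otimes\mathcal O(k). \tag{5}$$
To see this, represent a section over a disc by a closed form $\alpha'+d\bar\zeta\wedge\alpha''$ on the blown-up twistor space. For a holomorphic choice of $h(\zeta)$, we have $\partial_{\bar\zeta}\alpha'=D_h\alpha''$. Both $\alpha'$ and $\alpha''$ are locally uniformly bounded in $L^2$. Pairing with cutoffs of a harmonic form $u$ shows that $\langle\alpha',u\rangle$ is holomorphic in $\zeta$.

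The fibre $\mathcal R^k\otimes\mathbb C_\zeta$ injects into the cohomology over $\zeta$. So (5) is injective on all fibres. Hence $\mathcal R^k$ is locally free, and $\mathcal R^k(-k)$ has no summand of positive degree. Its dual is the corresponding bundle for $E^*$ in the complementary degree, so it has no summand of negative degree either.

Thus $\mathcal R^k(-k)$ is trivial, and the image of (5) is a constant subspace $\mathcal I^k\subset\mathcal H^k$. The form $Q$ is nondegenerate on $\mathcal I$.

**Polarization.** Multiplication by $D_0D_1\varphi$ sends our representatives to exact forms with $L^2$ primitives. In the local case, the same is true of multiplication by $D_0D_1|v|^2$. So $N$ preserves $\mathcal I$. It acts there as a nonzero multiple of the conjugate symplectic form in the global case, and as $\pm\sigma$ in the local case.

The graded dimensions of $\mathcal I$ are symmetric, so $\mathcal I$ inherits hard Lefschetz and positivity from $\mathcal H$. This proves the global assertions. In the local case, tangent vectors act on the Koszul factor by contraction, and contractions satisfy (3). Since $\sigma$ was arbitrary, $\mathcal I$ is a polarized module.

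**Condition (L1).** Near $\ell_x$, the complex $K$ is a direct sum over the branches of $Y$. By Propositions 3.3 and 4.1, a standard chart identifies each summand with a flat model as in the local case.

The flat model comes from a complex of graded modules on $T_x$. In its minimal free resolution, a generator of internal degree $e$ contributes $\mathcal O(-e)$ to the restriction to $\ell_0$. Purity forces $e=-k$ in cohomological degree $k$. So the differential is linear, and dilations act on each $\mathcal R^k$ by a scalar. By Lemma 3.4, the identifications of fibres with the flat model glue along $\ell_x$. This proves (L1) and shows that $A_x$ is polarized.

**Condition (L2).** The determinant of the normal bundle of $\mathrm{Tw}\,\hat Y\to Z$ is $\mathcal O(2c)$. So the trace map and the metric of $E$ give a pairing
$$K\otimes\overline{\tau^*K}\to\mathcal O_Z.$$
By (F2), it induces parallel sesquilinear pairings between the bundles $A^k$ and $A^{-k}$.

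Asymptotic isomorphisms are compatible with duals and conjugates, so these pairings can be computed in the flat model. There the trace is integration of forms. The pairings therefore equal $Q$, up to constants depending only on degrees and dimensions. Hence $Q$ is parallel.

The action of the parallel positive bivector of $M$ is also parallel, because it is given by the holomorphic Atiyah class. The metric of §5 is determined by these two tensors, so it is parallel. ∎

## 7. The decomposition theorem

Consider a finite stratification of $M$ by connected locally closed trianalytic submanifolds. Give the twistor space of a stratum of codimension $c$ the perversity $c$. This defines a t-structure on the derived category of all $\mathcal O_Z$-modules [BBD, §2.1].

The local cohomology of $\mathcal O_Z$ along such a stratum vanishes below degree $2c$. This has two consequences for a coherent complex.

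- It is perverse if its fibres on each stratum of codimension $c$ lie in degrees $|k|\le c$.
- If moreover $|k|<c$ on a closed stratum, it is the intermediate extension across that stratum.

For $Y$ of codimension $c$, define $IC(Y,E)$ as a coherent complex supported on $\mathrm{Tw}\,Y$ such that, for some stratification:

- it equals $\mathrm{Tw}(E)\langle c\rangle$ along the dense stratum of $Y$;
- its fibres on every stratum of codimension $c'>c$ lie in degrees $|k|<c'$.

These conditions survive refinement of the stratification. Such a complex is an intermediate extension, so it is unique. Existence is proved below. The conditions also show that
$$IC(Y,E)^\vee=IC(Y,E^*),\qquad IC(Y_1,E_1)\boxtimes IC(Y_2,E_2)=IC(Y_1\times Y_2,E_1\boxtimes E_2), \tag{6}$$
where the second identity is on $\mathrm{Tw}(M\times M)$.

Linear complexes are closed under $\langle k\rangle$ and tensor products. They are also closed under direct summands. Indeed, a summand $K'$ of $\mathrm{Lin}(A)$ determines a summand $A'$ of $A$. The composite $\mathrm{Lin}(A')\to K'$ is an isomorphism on the central fibre, hence near it.

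We will also use the following remark. If the total fibre dimension of a perfect complex is constant along a submanifold, then a minimal free model has zero differential along it. So vectors tangent to the submanifold act by zero on the fibre.

**Lemma 7.1.** *Let $K$ be linear, and suppose that each $A_x$ satisfies hard Lefschetz for some bivector. Then $K$ is a finite direct sum of complexes $IC(Y,E)$.*

*Proof.* Stratify $M$ so that $\dim A_x$ is constant on strata. Let $x$ lie in a stratum $\Sigma$ of codimension $c$. By the remark, $A_x$ is a module over the exterior algebra of the normal space, which has $2c$ generators.

Hard Lefschetz implies that $A_x$ lies in degrees $|k|\le c$, and that the top exterior power maps $A_x^{-c}$ bijectively to $A^c_x$. So $A_x^{-c}$ generates a free submodule. Free modules over an exterior algebra are injective, so this submodule has a complement $A'$. The complement lies in degrees $|k|<c$.

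The linear complex of the free part is a Koszul resolution. So $K$ is perverse, and near $\Sigma$ it is locally the direct sum of $\mathrm{Tw}(A^c|_\Sigma)\langle c\rangle$ and an intermediate extension from the complement of $\Sigma$. There are no nonzero morphisms between these two summands in either direction. The decomposition is therefore canonical, and it glues.

By induction on $c$, the complex $K$ is the direct sum, over all strata, of the intermediate extensions of $\mathrm{Tw}(A^c|_\Sigma)\langle c\rangle$. Each summand is coherent and satisfies the strict bounds on deeper strata.

Let $Y=\overline\Sigma$. The degree $c$ cohomology sheaf of the corresponding summand, pulled back to $\mathrm{Tw}\,\hat Y$, is a coherent extension of $\mathrm{Tw}(A^c|_\Sigma)$. By (L2) and Lemma 3.2, $A^c|_\Sigma$ is an instanton on $\hat Y$. ∎

**Proof of Theorem C(1), (2).** By Proposition 6.2 and Lemma 7.1, $IC(Y,E)$ exists and is a direct summand of $K(Y,E)$. Both statements pass to summands. ∎

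This also shows that $IC(Y,E)$ is linear, and that its fibres are summands of polarized modules.

**Proof of Theorem C(3).** Duals are covered by (6). Let $K=K_1\otimes K_2$, where $K_i=IC(Y_i,E_i)$. This complex is linear. Stratify $M$ so that its fibre dimension is constant on strata.

Take the difference of the relative Atiyah classes of the two factors, square it, and contract with the parallel positive bivector of $M$. We obtain a morphism
$$\kappa:K\to K[2](-2).$$

By (6), the fibre $A$ of $K$ at $x$ is the fibre at $(x,x)$ of an intersection complex on $M\times M$. So it is a summand of a polarized $\Lambda^\bullet(T_x\oplus T_x)$-module. Let $T$ be the diagonal and $T'$ the antidiagonal. Then $T$ gives the module structure associated with $K$, and $\kappa$ acts on $A$ as a nonzero multiple of a positive bivector $N'\in\Lambda^2T'$.

By Lemma 5.2, in a standard chart,
$$K\cong\bigoplus_k\mathrm{Lin}(A_k)[-k].$$
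The fibre of $\mathrm{Lin}(A_k)$ at a nearby point $v$ is $H(A_k,e_v)$, which satisfies hard Lefschetz for $N$. On a stratum of codimension $c$, the remark above gives $N^{c+1}=0$ on this fibre. So the fibre lies in degrees $[-c,c]$, and $\mathrm{Lin}(A_k)$ is perverse.

It follows that ${}^p\mathcal H^k(K)$ is locally $\mathrm{Lin}(A_k)$, and in particular coherent. By Lemma 5.2(2), the map
$$\kappa^k:{}^p\mathcal H^{-k}(K)\to{}^p\mathcal H^k(K)(-2k)$$
is an isomorphism on all fibres, hence an isomorphism. Deligne's Lefschetz splitting criterion [De] now gives a global isomorphism
$$K\cong\bigoplus_k{}^p\mathcal H^k(K)[-k].$$

Each ${}^p\mathcal H^k(K)(-k)$ is therefore linear. Its fibres $A_k$ satisfy hard Lefschetz, by Lemma 5.2(1) with $v=0$. Lemma 7.1 finishes the proof. ∎

**Proof of Theorem C(4).** Let $\zeta$ be generic, and let $Y\subset X_\zeta$ be an irreducible subvariety, of complex dimension $2m>0$. It is trianalytic by (F1). We first show that every stable reflexive sheaf on $\hat Y$ is an instanton, following the argument of [V3, Theorem 3.19].

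For a reflexive sheaf $F$ on $\hat Y$ and $i=1,2$, the class $\nu_*\mathrm{ch}_i(F)$ is a rational Hodge class on $X_\zeta$. It is thus $SU(2)$-invariant. Hence
$$\int_{\hat Y}\mathrm{ch}_i(F)\,\omega_L^{2m-i}$$
is independent of the induced complex structure $L$. Taking $i=1$ and replacing $L$ by $-L$ gives $\deg F=0$.

Suppose $F$ is stable, and let $I$ be the complex structure $\zeta$. The curvature $\Theta$ of the admissible metric is primitive of type $(1,1)$ for $I$. Write $\Theta=\Theta_0+\Theta_1$, where $\Theta_0$ is $SU(2)$-invariant and $\Theta_1$ has type $(2,0)+(0,2)$ for $J$. The pointwise Hodge–Riemann relations give
$$\mathrm{tr}(\Theta\wedge\Theta)\wedge(\omega_I^{2m-2}-\omega_J^{2m-2})=C|\Theta_1|^2\,\mathrm{vol},\qquad C\ne0.$$
By (F4) the integral of the left side vanishes. So $\Theta_1=0$, and $F$ is an instanton.

Now induct on the dimension of the support, starting from skyscrapers, which are shifts of the complexes $IC(\{x\},\mathbb C)_\zeta$. All degrees vanish, so Jordan–Hölder filtrations exist on each $\hat Y$. Hence, modulo sheaves of smaller dimension, every coherent sheaf is an iterated extension of sheaves $\nu_*F$ with $F$ stable and reflexive.

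There is a natural map $\mathcal H^c(IC(Y,F)_\zeta)\to\nu_*F$, since $F$ is the reflexive hull of the pullback of the source. Its kernel and cokernel have smaller support, as do the other cohomology sheaves of $IC(Y,F)_\zeta$. This completes the induction. ∎

## 8. The equivalences

For any $\zeta$, let $\mathcal T_\zeta\subset D^b_{\rm coh}(X_\zeta)$ be the triangulated subcategory generated by the complexes $IC(Y,E)_\zeta$.

**Proposition 8.1.** *The dg categories of the objects $IC(Y,E)_\zeta$, for $\zeta\in\mathbb P^1$, are formal. They are quasi-equivalent to one another, compatibly with the labels $(Y,E)$.*

*Proof.* Choose a bounded below injective resolution $I_K$ on $Z$ of each $K=IC(Y,E)$. The complexes
$$\mathcal C(K,K')=\pi_*\mathcal Hom^\bullet(I_K,I_{K'})$$
form a sheaf of dg categories on $\mathbb P^1$. Their terms are torsion-free, because a local parameter on $\mathbb P^1$ acts surjectively on injective $\mathcal O_Z$-modules. By Theorem C(1) and (3),
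$$\mathcal H^k\mathcal C(K,K')=R^k\pi_*(K^\vee\otimes K')$$
is a sum of copies of $\mathcal O(k)$.

Choose a point $\infty\in\mathbb P^1$ and form the décalage
$$(\eta\mathcal C)^k=\{\alpha\in\mathcal C^k(-k\infty):d\alpha\in\mathcal C^{k+1}(-(k+1)\infty)\}.$$
By the Leibniz rule, this is again a sheaf of dg categories. Since the cohomology of $\mathcal C$ is torsion-free,
$$\mathcal H^k(\eta\mathcal C)=\mathcal H^k(\mathcal C)(-k\infty).$$
These are *trivial* vector bundles.

Let $\mathcal A^{0,\bullet}$ be the Dolbeault algebra of $\mathbb P^1$, and define the dg category
$$\mathcal D=\Gamma(\mathbb P^1,\mathcal A^{0,\bullet}\otimes_{\mathcal O}\eta\mathcal C).$$
Its morphism complexes compute hypercohomology, so $H^k\mathcal D=H^0(\mathbb P^1,\mathcal H^k(\eta\mathcal C))$. Consequently, evaluation
$$\mathcal D\to(\eta\mathcal C)\otimes\mathbb C_\zeta$$
is a quasi-equivalence for every $\zeta$. It remains to identify the target. Let $f$ be a local parameter at $\zeta$.

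Suppose $\zeta\ne\infty$. Then the target is $\mathcal C\otimes\mathbb C_\zeta$. The kernel of $f$ on $I_K$ is an injective resolution of $K_\zeta[-1]$ on $X_\zeta$. Restriction to these kernels is a dg functor. On cohomology it is the base change map
$$\mathcal H^k\mathcal C(K,K')\otimes\mathbb C_\zeta\to\mathrm{Ext}^k(K_\zeta,K'_\zeta).$$
This is bijective, since all the direct images are locally free.

Suppose $\zeta=\infty$. Then $f^k\alpha\mapsto[\alpha\bmod f]$ defines a functor
$$(\eta\mathcal C)\otimes\mathbb C_\infty\to H^*(\mathcal C\otimes\mathbb C_\infty).$$
It kills boundaries: the class of $d\alpha/f$ in $\mathcal H^{k+1}\mathcal C$ is torsion, hence zero. By the formula for $\mathcal H^k(\eta\mathcal C)$, it is a quasi-equivalence. So $\mathcal D$ is formal.

Since $\infty$ was arbitrary, the proposition follows. ∎

Passing to twisted complexes gives exact equivalences
$$\Phi:\mathcal T_\zeta\to\mathcal T_{\zeta'},\qquad \Phi(IC(Y,E)_\zeta)=IC(Y,E)_{\zeta'},$$
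induced by dg quasi-equivalences. In particular $\Phi(\mathcal O)=\mathcal O$ and $\Phi(\mathbb C_x)=\mathbb C_x$. The space $\mathrm{Hom}(G,\mathbb C_x[k])$ is dual to $H^{-k}(G\otimes^L\mathbb C_x)$. So for all $G$, $x$ and $k$,
$$\dim H^k(\Phi G\otimes^L\mathbb C_x)=\dim H^k(G\otimes^L\mathbb C_x). \tag{7}$$

**Proof of Theorem A.** For generic $\zeta$ we have $\mathcal T_\zeta=D^b_{\rm coh}(X_\zeta)$, by Theorem C(4). A complex lies in $D^{\le0}$ exactly when all its fibres do. By (7), $\Phi$ identifies the subcategories $D^{\le0}$, hence also their right orthogonals, and hence the hearts. Supports, ranks and local freeness are also determined by the numbers in (7). Formality is Proposition 8.1. ∎

**Proof of Theorem B.** Let $E$ be an instanton on $M$, and let $K=IC(M,E)$. For every $\zeta$, the local cohomology of $K_\zeta$ along each non-open stratum vanishes in degrees at most $1$. So $\tau_{\le0}K_\zeta=E_\zeta$.

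Fix a generic $\zeta_0$ and an arbitrary $\zeta$, and consider $\Phi:\mathcal T_{\zeta_0}\to\mathcal T_\zeta$. By Theorem C(4), $E_{\zeta_0}$ belongs to $\mathcal T_{\zeta_0}$.

By the acyclicity lemma and Serre's criterion, a complex $G\in D^{\le0}_{\rm coh}$ with bounded cohomology is a reflexive sheaf if and only if
$$\mathrm{codim}_{\mathbb C}\{x:H^{-k}(G\otimes^L\mathbb C_x)\neq0\}\ge k+2\qquad\text{for all }k>0.$$
By (7), these subsets of $M$ are the same for $E_{\zeta_0}$ and for $\Phi(E_{\zeta_0})$. So $\Phi(E_{\zeta_0})$ is a reflexive sheaf.

Apply $\Phi$ to the map $E_{\zeta_0}\to K_{\zeta_0}$. We get a map $\Phi(E_{\zeta_0})\to K_\zeta$ whose cone, again by (7), is supported in complex codimension at least two. Reflexivity then gives
$$\Phi(E_{\zeta_0})\cong E_\zeta.$$
This holds for all instantons at once, and $\Phi$ is induced by a dg quasi-equivalence. Both assertions of the theorem follow. ∎

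## References

[AB] D. Arinkin, R. Bezrukavnikov, *Perverse coherent sheaves*, Mosc. Math. J. 10 (2010).

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[BMS] B. Bhatt, M. Morrow, P. Scholze, *Integral p-adic Hodge theory*, Publ. Math. IHÉS 128 (2018).

[BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

[CK] E. Cattani, A. Kaplan, *Polarized mixed Hodge structures and the local monodromy of a variation of Hodge structure*, Invent. Math. 67 (1982).

[CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[CS] X. Chen, S. Sun, *Reflexive sheaves, Hermitian-Yang-Mills connections, and tangent cones*, arXiv:1912.09561.

[dCM] M. de Cataldo, L. Migliorini, *The Hodge theory of algebraic maps*, Ann. Sci. ÉNS 38 (2005).

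[DCP] C. De Concini, C. Procesi, *Wonderful models of subspace arrangements*, Selecta Math. 1 (1995).

[De] P. Deligne, *Décompositions dans la catégorie dérivée*, in Motives, Proc. Sympos. Pure Math. 55 (1994).

[DF] H. Donnelly, C. Fefferman, *L²-cohomology and index theorem for the Bergman metric*, Ann. of Math. 118 (1983).

[Gr] M. Gromov, *Kähler hyperbolicity and L²-Hodge theory*, J. Differential Geom. 33 (1991).

[KL] D. Kaledin, M. Lehn, *Local structure of hyperkähler singularities in O'Grady's examples*, Mosc. Math. J. 7 (2007).

[KV] D. Kaledin, M. Verbitsky, *Non-Hermitian Yang–Mills connections*, Selecta Math. 4 (1998).

[MM] E. Markman, S. Mehrotra, *A global Torelli theorem for rigid hyperholomorphic sheaves*, arXiv:1310.5782.

[MMV] E. Markman, S. Mehrotra, M. Verbitsky, *Rigid hyperholomorphic sheaves remain rigid along twistor deformations of the underlying hyparkähler manifold*, arXiv:1706.09348.

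[MO] F. Meazzini, C. Onorati, *Deformations of twisted sheaves and formality results*, arXiv:2509.03180.

[Sch] C. Schnell, *Holonomic D-modules on abelian varieties*, arXiv:1307.1937.

[Si] C. Simpson, *Mixed twistor structures*, arXiv:alg-geom/9705006.

[SW] B. Sibley, R. Wentworth, *Analytic cycles, Bott–Chern forms, and singular sets for the Yang–Mills flow on Kähler manifolds*, Adv. Math. 279 (2015).

[Ti] G. Tian, *Gauge theory and calibrated geometry, I*, Ann. of Math. 151 (2000).

[V1] M. Verbitsky, *Hyperholomorphic bundles over a hyperkähler manifold*, J. Algebraic Geom. 5 (1996).

[V2] M. Verbitsky, *Desingularization of singular hyperkähler varieties I, II*, arXiv:alg-geom/9611015, alg-geom/9612013.

[V3] M. Verbitsky, *Hyperholomorphic sheaves and new examples of hyperkähler manifolds*, arXiv:alg-geom/9712012.

[V4] M. Verbitsky, *Hyperkähler manifolds with torsion, supersymmetry and Hodge theory*, arXiv:math/0112215.

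[V5] M. Verbitsky, *Coherent sheaves on general K3 surfaces and tori*, arXiv:math/0205210.

[V6] M. Verbitsky, *Coherent sheaves on generic compact tori*, arXiv:math/0310329.
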